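\documentclass[11pt]{article}
\usepackage{times}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\zA{{\mathbb A}}
\def\zB{{\mathbb B}}
\def\zS{{\mathbb S}}
\def\cF{{\mathcal F}}
\def\cV{{\mathcal V}}
\def\ba{{\bf a}}
\def\bb{{\bf b}}
\def\bd{{\bf d}}
\def\be{{\bf e}}
\def\bu{{\bf u}}
\def\bv{{\bf v}}
\def\bx{{\bf x}}
\def\by{{\bf y}}
\def\one{{\bf 1}}
\def\zz{{\underline 0}}
\def\Cg{{\sf Cg}}
\def\Sg{{\sf Sg}}
\def\Tol{{\sf Tol}}
\def\var{{\sf var}}
\let\sse=\subseteq
\let\ov=\overline
\let\wh=\widehat
\let\ve=\varepsilon

\begin{document}

\title{Edges of finite algebras and Park's conjecture\\ for Taylor varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Park conjectured in 1976 that a finite algebra of finite signature has a finite basis of identities whenever the subdirectly irreducible members of its variety have bounded finite size. We prove this conjecture for all algebras with a Taylor term, that is, for all finite algebras whose variety omits type~\one. More generally, every residually finite variety of finite signature with a Taylor term is finitely based. This extends the finite basis theorems of Baker, of McKenzie, of Willard, and of Kearnes, Szendrei, and Willard to every nontrivial idempotent Mal'cev condition.

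The proof does not use commutator theory. The Taylor term is needed only to supply a single semilattice, majority, or affine edge in the sense of Bulatov.
\end{abstract}

\section{Introduction}\label{sec:introduction}

The dichotomy theorem for the Constraint Satisfaction Problem \cite{Bul17,Zhuk} singles out the finite algebras that have a Taylor term or, equivalently, generate a variety omitting type~\one. Much of their structure theory was developed on the way to that theorem. In particular, Bulatov \cite{Bul04,Bul16} showed that a finite idempotent algebra of this kind is connected by edges, near which some term operation behaves like a semilattice, majority, or affine operation; see also \cite{BBBKZ}. One would like to know whether such local information also settles the classical global problems of universal algebra, which have usually required stronger assumptions on congruences.

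One of the oldest of these problems asks which finite algebras of finite signature are finitely based. Not all of them are \cite{Lyndon}, and the property is undecidable \cite{McK96c}. The search for a general sufficient condition has been guided by a conjecture of Park \cite{Park}, also known as J\'onsson's finite basis problem: a finite algebra is finitely based if its variety has a finite residual bound. For a survey see \cite{Wil04}. The conjecture holds for congruence distributive varieties by the theorem of Baker \cite{Baker}. It was proved for congruence modular varieties by McKenzie \cite{McK87}, and for congruence meet-semidistributive varieties by Willard \cite{Wil00}. Kearnes, Szendrei, and Willard \cite{KSW16,KSW22} unified these results by proving it for varieties with a difference term. All these varieties have a Taylor term, but very simple combinations of semilattice and affine edges already rule out a difference term. For instance, the multiplicative semigroup $\{1,-1,0\}$ has the Taylor term $xyz$, while a term $d$ with $d(x,x,y)=y$ in this semigroup involves only its last variable, and so is not a Mal'cev operation on the group $\{1,-1\}$.

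In this paper we prove Park's conjecture for all Taylor varieties. The main result, Theorem~\ref{the:basis}, states that \emph{every residually finite variety of finite signature with a Taylor term is finitely based}. By \cite{Taylor}, every nontrivial idempotent Mal'cev condition implies the existence of a Taylor term, so the theorem covers all such conditions at once. As in the work of Kearnes and Willard \cite{KW} on meet-semidistributive varieties, neither local finiteness nor a common bound on the subdirectly irreducible algebras has to be assumed. Residual finiteness cannot be weakened to residual countability: McKenzie \cite{McK96a} found a nonfinitely based finite algebra with a semilattice operation whose variety is residually countable. We also show that a proposed residual bound for a finite Taylor algebra can be tested by an algorithm, and that a basis can then be computed (Corollary~\ref{cor:algorithm}). No claim is made about varieties without a Taylor term.

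The core of the paper is Theorem~\ref{the:limit}. It implies that an infinite ultraproduct of subdirectly irreducible algebras cannot both have a Taylor term and be residually finite. In a hypothetical counterexample we find a definable congruence of finite index that determines which polynomials collapse the monolith. One edge then yields a Mal'cev polynomial on a finite set, and this polynomial allows us to prove that any two nonzero congruences below the definable one intersect nontrivially. Several ingredients are borrowed. Shortening a long translation by the pigeonhole principle goes back to \cite{Baker}, and the use of compactness to J\'onsson \cite{Jonsson}; Lemma~\ref{lem:tame} is in the spirit of \cite{KW}. Twin polynomials and idempotent polynomials with minimal range come from tame congruence theory \cite{HM,Kiss}. Comparing congruences by the polynomials that collapse them is an idea used extensively in \cite{Bul17}.

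\section{Preliminaries}\label{sec:preliminaries}

Our terminology is that of \cite{BS,HM}. \emph{All signatures are finite}, but algebras are finite or idempotent only when we say so. The universe of an algebra $\zA$ is $A$, and $\zz$ is the equality relation. For a binary relation $R$ and a set $C$ we write $R|_C=R\cap C^2$. The \emph{index} of a congruence is the number of its blocks. The \emph{monolith} of a subdirectly irreducible algebra is its least nonzero congruence.

A \emph{Taylor term} of an algebra or variety is a term $t(x_1,\dots,x_n)$ that satisfies $t(x,\dots,x)=x$ and, for every $i$, some identity $t(u_1,\dots,u_n)=t(v_1,\dots,v_n)$ with all $u_j,v_j\in\{x,y\}$, $u_i=x$, and $v_i=y$. A locally finite variety has a Taylor term if and only if it omits type \one\ \cite[Chapter~9]{HM}.

A pair $\be=(a,b)$ is \emph{nontrivial} if $a\ne b$, and a congruence $\theta$ \emph{separates} $\be$ if $\be\notin\theta$. Two pairs are congruent modulo $\theta$ if they are so in each component. The \emph{rank} of a nontrivial pair is the least index of a congruence that separates it. An algebra is \emph{residually finite} if all ranks are finite. A variety is \emph{residually finite} if all its members are or, equivalently, if all its subdirectly irreducible members are finite. It has a \emph{finite residual bound} if their sizes have a finite upper bound.

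A \emph{polynomial} of $\zA$ is an operation $t(\bx,\ba)$, where $t$ is a term and $\ba$ is a tuple of parameters from $A$. It is a polynomial \emph{over} $B$ if the parameters are taken from $B$. A \emph{basic translation} is obtained from a basic operation by fixing all arguments but one, and a \emph{translation of length} $k\ge0$ is a composition of $k$ basic translations. For $\be=(a,b)$, a unary polynomial $f$, and a binary polynomial $P$ we set
$$
f(\be)=(f(a),f(b)),\qquad P[\be]=(P(a,b),P(b,a)).
$$
We say that $f$ \emph{collapses} a relation $R$ if $f(\be)$ is trivial for every $\be\in R$.

A \emph{tolerance} is a reflexive and symmetric compatible binary relation. The least tolerance containing $\be$ is
$$
\Tol_\zA(\be)=\{P[\be]\mid P\text{ is a binary polynomial of }\zA\}.
$$
Its transitive closure is the congruence $\Cg(\be)$ generated by $\be$. This congruence is also the equivalence relation generated by the pairs $p(\be)$, where $p$ is a translation. A chain of such pairs stays within one block of any congruence containing $\be$, which gives the following fact.

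\begin{lemma}\label{lem:chain}
Let $\kappa$ be a congruence, $C$ a $\kappa$-block, and $\be\in\kappa$. If a unary polynomial $f$ does not collapse $\Cg(\be)|_C$, then there is a translation $p$ such that $p(\be)\in C^2$ and $fp(\be)$ is nontrivial.
\end{lemma}

Let $\sigma$ be a congruence. Two polynomials are \emph{$\sigma$-twins} if they can be written as $t(\bx,\ba)$ and $t(\bx,\bb)$ with the same term $t$ and with $\ba,\bb$ componentwise $\sigma$-related. Twins induce the same operation modulo $\sigma$, and substituting twins into twins gives twins. We call a pair $\be$ \emph{$\sigma$-central} if, for all binary $\sigma$-twins $P,P'$, the pair $P[\be]$ is trivial if and only if $P'[\be]$ is trivial.

\section{Finite algebras: Edges and twins}\label{sec:finite}

\subsection{From edges to snags}

Let $\zA$ be a finite idempotent algebra. Following \cite{Bul16}, $ab$ is an \emph{edge} if there are a congruence $\theta$ of the subalgebra $\Sg(a,b)$ that separates $(a,b)$, and a term operation that induces one of the following: a semilattice operation on the set $\{a^\theta,b^\theta\}$ of two $\theta$-blocks, a majority operation on this set, or the operation $x-y+z$ of an abelian group on $\Sg(a,b)/\theta$.

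\begin{theorem}[Bulatov {\cite[Theorem 1]{Bul16}}]\label{the:edges}
In a finite idempotent algebra with a Taylor term any two elements are connected by a path of edges.
\end{theorem}

We use only one feature that the three types of edges share. A \emph{snag} in an algebra consists of two disjoint nonempty finite sets $E_0,E_1$ and a binary polynomial $*$ such that
$$
E_0*E_0\sse E_0,\qquad E_0*E_1\sse E_1,\qquad E_1*E_0\sse E_1.
$$

\begin{corollary}\label{cor:snag}
A finite idempotent algebra with a Taylor term and at least two elements has a snag.
\end{corollary}

\begin{proof}
Take an edge $ab$, witnessed by $\theta$ and a term operation $g$. In the semilattice case choose the notation so that $b^\theta$ is the absorbing element. Let $E_0=a^\theta$ and $E_1=b^\theta$. Let $x*y$ be $g(x,y)$, $g(x,y,b)$, or $g(x,a,y)$ in the semilattice, majority, or affine case, respectively.
\end{proof}

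Snags with $|E_0|=|E_1|=1$ are the 1-snags of \cite{HM}, and the corollary can also be derived from \cite[Theorem~7.2]{HM}.

\subsection{A Mal'cev polynomial}

In the rest of this section $\zB$ is a finite algebra, $\sigma$ is a congruence of $\zB$, $D$ is a $\sigma$-block, and $\tau\sse D^2$ is a relation with the following properties.
\begin{itemize}
\item[(H1)] $\zB$ has a snag with $E_0\times E_1\sse\tau$.
\item[(H2)] If a unary polynomial collapses $\tau$, then so do all its $\sigma$-twins.
\end{itemize}
By twins we mean $\sigma$-twins.

\begin{lemma}\label{lem:malcev}
There are a unary polynomial $f$ with $W=f(D)\sse D$ and a ternary polynomial $m$ such that
\begin{itemize}
\item[(1)] $f$ is the identity on $W$ and does not collapse $\tau$;
\item[(2)] if unary twins $g,g'$ map $W$ into $W$ and $g$ permutes $W$, then $g'$ permutes $W$;
\item[(3)] $m(W^3)\sse W$, and $m(x,y,y)=m(y,y,x)=x$ for all $x,y\in W$.
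\end{itemize}
\end{lemma}

\begin{proof}
Let $\cF_0$ consist of the restrictions to $D$ of the unary polynomials $g$ with $g(E_0)\sse E_0$ and $g(E_1)\sse E_1$. These restrictions map $D$ into $D$. Call two mappings $D\to D$ adjacent if they are restrictions of twins, and let $\cF$ be the closure of $\cF_0$ under adjacency. The set $\cF_0$ is closed under composition, and adjacency is preserved by composition on either side with a polynomial mapping $D\to D$. Hence $\cF$ is closed under composition. By (H1) no member of $\cF_0$ collapses $\tau$, and by (H2) no member of $\cF$ does.

Choose a polynomial $f$ whose restriction is in $\cF$ and for which $|f(D)|$ is as small as possible. Replacing $f$ with a power we may assume $ff=f$. This gives (1).

(2) Some power $g^k$, $k\ge1$, is the identity on $W$. Then $g^kf$ agrees with $f$ on $D$, so the restriction of its twin $(g')^kf$ is in $\cF$. By minimality $(g')^k(W)=W$, and so $g'$ permutes $W$.

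(3) For $a\in E_0$ the mappings $x*a$ and $a*x$ are in $\cF_0$. Therefore $x*w$ and $w*x$ are in $\cF$ for all $w\in W$, and so are $f(f(x)*w)$ and $f(w*f(x))$. By minimality the last two mappings have range $W$. Thus $x\cdot y=f(x*y)$ is a quasigroup operation on $W$. Its divisions $x\backslash y$ and $x/y$ are obtained by iterating left and right multiplication $|W|!-1$ times, so they are restrictions of polynomials. The standard formula $m(x,y,z)=(x/(y\backslash y))\cdot(y\backslash z)$ gives the required polynomial.
\end{proof}

\subsection{Central pairs}

A tolerance is \emph{minimal} if it is minimal among the tolerances different from $\zz$. Let $f,W,m$ be as in Lemma~\ref{lem:malcev}.

\begin{prop}\label{pro:central}
Let $\be\in\sigma$ be such that $T=\Tol_\zB(\be)$ is minimal and $f$ does not collapse $T|_D$. Then $\be$ is $\sigma$-central.
\end{prop}

\begin{proof}
Let $\be=(a,b)$, and let $K$ be the $\sigma$-block containing $a,b$. As $f$ does not collapse $T|_D$, there is a nontrivial pair $(r,s)\in T|_W$. Every nontrivial pair from $T$ generates $T$ as a tolerance, and therefore generates the congruence $\Cg(\be)$.

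\medskip
\noindent
{\sc Claim.} For every nontrivial $\bd\in T$ there is a unary polynomial $q$ with $q(\bd)=(r,s)$.

\smallskip
The pairs from $W^2$ of the form $q(\bd)$ make up a reflexive relation on $W$ that is preserved by $m$. Since $m$ is a Mal'cev operation on $W$, this is an equivalence relation. As $(r,s)\in\Cg(\bd)\sse\sigma$, there is a chain in $D$ from $r$ to $s$ in which every link, up to orientation, is the image of $\bd$ under a translation. Applying $f$ to the chain we see that $r$ and $s$ are equivalent. The claim is proved.

\medskip
Suppose that $P,P'$ are binary twins such that $P[\be]$ is nontrivial and $P'[\be]$ is trivial. Take $q$ with $q(P[\be])=(r,s)$, and replace $P,P'$ with $fqP,fqP'$. Now both polynomials map $K^2$ into $W$, $P[\be]=(r,s)$, and $P'[\be]=(w,w)$ for some $w\in W$. Consider the twins
$$
H(x,y)=m(P(x,y),P'(x,y),w),\qquad H'(x,y)=m(P'(x,y),P'(x,y),w).
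$$
Here $H'$ is constant on $K^2$, while $H(a,b)=r$ and $H(b,a)=s$. The element $H(b,b)$ differs from $r$ or from $s$, so one of the polynomials $H(x,b)$, $H(b,x)$ takes different values at $a$ and $b$. Denote it by $h$. It has a twin $h'$ that is constant on $K$.

Since $\be\in\Cg(r,s)$, Lemma~\ref{lem:chain} gives a translation $p$ with $p(r),p(s)\in K$ and $hp(r)\ne hp(s)$. Note that $p(D)\sse K$. By the Claim there is a unary polynomial $q'$ such that $q'hp$ fixes $r$ and $s$. The twins $\ell=fq'hp$ and $\ell'=fq'h'p$ map $D$ into $W$. The first one fixes $r$ and $s$, and the second one has a constant value $w'\in W$ on $D$. As $r$ and $w'$ are $\sigma$-related,
$$
g(x)=m(x,\ell(x),r)\qquad\text{and}\qquad g'(x)=m(x,\ell'(x),w')
$$
are twins, and they map $W$ into $W$. But $g'$ is the identity on $W$, whereas $g(r)=g(s)=r$. This contradicts Lemma~\ref{lem:malcev}(2).
\end{proof}

\section{Limits of subdirectly irreducible algebras}\label{sec:limits}

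Let $\zS$ be an algebra and $\mu\ne\zz$ a congruence of $\zS$. By \emph{definable} we mean first order definable with parameters in the structure $(\zS,\mu)$. We call $(\zS,\mu)$ a \emph{limit algebra} if
\begin{itemize}
\item[(L1)] every definable congruence other than $\zz$ contains $\mu$;
\item[(L2)] every countable set of formulas with parameters, possibly in infinitely many free variables, that is finitely satisfiable in $(\zS,\mu)$ is satisfiable in $(\zS,\mu)$.
\end{itemize}

\begin{lemma}\label{lem:ultraproduct}
Let $\zS_1,\zS_2,\dots$ be similar subdirectly irreducible algebras with monoliths $\mu_1,\mu_2,\dots$. Any nonprincipal ultraproduct of the structures $(\zS_n,\mu_n)$ is a limit algebra.
\end{lemma}

\begin{proof}
Since the signature is finite, being a nonzero congruence is a first order property of a relation. So (L1) is expressed by a scheme of first order sentences. These hold in every factor, hence in the ultraproduct. Condition (L2) is $\aleph_1$-saturation, which holds in every nonprincipal ultraproduct over a countable index set in a countable language \cite[Theorem~6.1.1]{CK}.
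\end{proof}

\begin{theorem}\label{the:limit}
If $(\zS,\mu)$ is a limit algebra, and $\zS$ is residually finite and has a Taylor term, then $\zS$ is finite.
\end{theorem}

Until the end of this section we assume that $(\zS,\mu)$ satisfies the hypotheses of the theorem and that $\zS$ is infinite. In particular, a congruence of finite index is not $\zz$, so it contains $\mu$ whenever it is definable.

\subsection{Three consequences of residual finiteness}

\begin{lemma}\label{lem:closed}
Let $\kappa$ be a definable congruence of finite index and $C$ a $\kappa$-block. Let $P_i,Q_i$, $1\le i\le n$, be binary polynomials such that
$$
R=\{(x,y)\in C^2\mid P_i(x,y)=Q_i(x,y)\text{ for some }i\}
$$
is an equivalence relation on $C$. If $\alpha|_C\sse R$ for some congruence $\alpha$ with $\zz\ne\alpha\sse\kappa$, then $\mu|_C\sse R$.
\end{lemma}

\begin{proof}
Define the \emph{depth} of $\be\in\kappa$ to be the least length of a translation $p$ with $p(\be)\in C^2\setminus R$, or $\infty$ if there is no such translation. As $\kappa\setminus(C^2\setminus R)$ is an equivalence relation, the pairs of infinite depth form a congruence $\lambda$. Clearly $\alpha\sse\lambda$ and $\lambda|_C\sse R$. By (L1) it suffices to show that $\lambda$ is definable. For every finite $k$ the set of pairs of depth $k$ is definable, so it suffices to show that the finite depths are bounded.

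Suppose they are not. Every pair of depth $k+1$ is mapped to a pair of depth $k$ by some basic translation. Hence by (L2) there are pairs $\be_0,\be_1,\dots$ such that $\be_k$ has depth $k$ and is the image of $\be_{k+1}$ under a basic translation. Let $\be_0=(a,b)$, a pair from $C^2\setminus R$. By residual finiteness there is a congruence $\theta\sse\kappa$ of finite index that separates the $n$ pairs $(P_i(a,b),Q_i(a,b))$. Every pair congruent to $\be_0$ modulo $\theta$ then belongs to $C^2\setminus R$. Choose $j<k$ such that $\be_j$ and $\be_k$ are congruent modulo $\theta$, and a translation $p$ of length $j$ with $p(\be_j)=\be_0$. We get $p(\be_k)\in C^2\setminus R$, although the depth of $\be_k$ is greater than $j$.
\end{proof}

The second consequence is an analogue of Fitting's lemma.

\begin{lemma}\label{lem:fitting}
For every unary polynomial $\ve$ there is $k$ such that $\ve^k$ and $\ve^{k+1}$ have the same kernel.
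\end{lemma}

\begin{proof}
Otherwise by (L2) there are pairs $\be_0,\be_1,\dots$ such that $\be_0$ is nontrivial, $\ve(\be_0)$ is trivial, and $\ve(\be_{k+1})=\be_k$ for all $k$. Let $\theta$ be a congruence of finite index that separates $\be_0$, and let $\be_j,\be_k$, $j<k$, be congruent modulo $\theta$. Then $\be_0=\ve^k(\be_k)$ is congruent to the trivial pair $\ve^k(\be_j)$, a contradiction.
\end{proof}

Call a nontrivial pair $\be$ \emph{tame} if the ranks of the nontrivial pairs from $\Cg(\be)$ have a finite upper bound. If $\zS$ lies in a variety with a finite residual bound, as in Park's conjecture, then all nontrivial pairs are tame and the next lemma is not needed.

\begin{lemma}\label{lem:tame}
Let $Z$ be a nonempty set of nontrivial pairs that is an intersection of countably many definable sets. Suppose that, for every $\be\in Z$, all nontrivial pairs from $\Cg(\be)$ belong to $Z$. Then $Z$ contains a tame pair.
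\end{lemma}

\begin{proof}
The condition $\bd\in\Cg(\be)$ is a countable disjunction of first order formulas. The same is true of the condition that $\bd$ is nontrivial of rank greater than a given $n$. Indeed, by compactness a nontrivial pair $\bd$ has rank greater than $n$ if and only if there is a finite set $F$ with $\bd\in F^2$ such that no equivalence relation on $F$ with at most $n$ blocks separates $\bd$ and is compatible with the partial operations induced on $F$. For each size of $F$ this is a first order statement.

Suppose that $Z$ contains no tame pair, and fix $n\ge1$. For every $\be\in Z$ there is a nontrivial $\bd\in\Cg(\be)$ of rank greater than $n$. By (L2), finitely many of the disjuncts above suffice to witness this for all $\be\in Z$. So there is a formula $\Phi_n(\be,\bd)$ which implies that $\bd$ is a nontrivial pair from $\Cg(\be)$ of rank greater than $n$, and such that every $\be\in Z$ satisfies $\Phi_n(\be,\bd)$ for some $\bd$. Any such $\bd$ is again in $Z$.

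Starting from a pair in $Z$ and applying $\Phi_n,\Phi_{n-1},\dots,\Phi_1$ in this order, we see that the set $\{\Phi_n(\be_{n+1},\be_n)\mid n\ge1\}$ is finitely satisfiable. By (L2) it has a solution. In this solution $\be_1$ is nontrivial and belongs to $\Cg(\be_n)$ for all $n$. A congruence separating $\be_1$ therefore separates every $\be_n$, and has infinite index. This contradicts residual finiteness.
\end{proof}

\subsection{Large congruences and twins}

Let $C$ be a block of a definable congruence $\kappa$ of finite index. A unary polynomial is \emph{live on $C$} if it does not collapse $\mu|_C$. A congruence $\alpha$ is \emph{large} if $\alpha\cap\beta\ne\zz$ for every congruence $\beta$ with $\zz\ne\beta\sse\mu$. Neither $\alpha$ nor $\beta$ is required to be definable. The intersection of two large congruences is clearly large.

By Lemma~\ref{lem:tame} there is a tame pair $\bv\in\mu$. We fix it, along with an upper bound $M$ for the ranks of the nontrivial pairs from $\Cg(\bv)$.

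\begin{lemma}\label{lem:large}
Let $\kappa$ and $C$ be as above, and let $f$ be live on $C$.
\begin{itemize}
\item[(1)] For every nontrivial $\be\in\kappa$ there is a translation $p$ such that $p(\be)\in C^2$ and $fp(\be)$ is nontrivial.
\item[(2)] If $f$ maps $\mu|_C$ into a congruence $\alpha$, then $\alpha$ is large.
\end{itemize}
\end{lemma}

\begin{proof}
(1) If $f$ collapsed $\Cg(\be)|_C$, then by Lemma~\ref{lem:closed}, applied to the kernel of $f$ on $C$, it would collapse $\mu|_C$. So Lemma~\ref{lem:chain} applies.

(2) Let $\zz\ne\beta\sse\mu$. Take a nontrivial $\be\in\beta$ and a translation $p$ as in (1). Then $p(\be)\in\mu|_C$, and $fp(\be)$ is a nontrivial pair from $\alpha\cap\beta$.
\end{proof}

\begin{lemma}\label{lem:count}
For any $a_0,\dots,a_M\in S$ there are $i<j$ such that $\Cg(a_i,a_j)$ is not large.
\end{lemma}

\begin{proof}
Otherwise some nontrivial pair belongs to $\Cg(\bv)$ and to all the $\Cg(a_i,a_j)$, $i<j$. It is separated by a congruence of index at most $M$. But such a congruence contains one of the pairs $(a_i,a_j)$.
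\end{proof}

\begin{prop}\label{pro:twins}
There is a definable congruence $\sigma$ of finite index such that, for every $\sigma$-block $C$, all $\sigma$-twins of a polynomial live on $C$ are live on $C$.
\end{prop}

\begin{proof}
For a definable congruence $\kappa$ of finite index, let $\kappa'$ consist of the pairs $(a,b)$ with the following property: for every binary polynomial $P$ and every $\kappa$-block $C$, the polynomial $P(a,x)$ is live on $C$ if and only if $P(b,x)$ is. This is an equivalence relation preserved by translations, hence a congruence.

Suppose $(a,b)\notin\kappa'$; say, $P(a,x)$ is live on $C$ and $P(b,x)$ is not. For $(x,y)\in\mu|_C$ we have
$$
P(a,x)\equiv P(b,x)=P(b,y)\equiv P(a,y)\pmod{\Cg(a,b)}.
$$
By Lemma~\ref{lem:large}(2) the congruence $\Cg(a,b)$ is large. So by Lemma~\ref{lem:count} the index of $\kappa'$ is at most $M$.

If in the definition of $\kappa'$ we fix $C$ and the term defining $P$, and quantify over the parameters of $P$, we obtain a definable equivalence relation. The congruence $\kappa'$ is the intersection of these relations. Only finitely many equivalence relations contain $\kappa'$, so $\kappa'$ is definable.

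If $\kappa_1\sse\kappa_0$ are definable congruences of finite index, then $\kappa_1'\sse\kappa_0'$. Indeed, $\mu\sse\kappa_1$, so a polynomial is live on a $\kappa_0$-block if and only if it is live on one of the $\kappa_1$-blocks inside it. Therefore the sequence given by $\kappa_0=S^2$ and $\kappa_{i+1}=\kappa_i'$ is descending. All its members have index at most $M$, so one of them, $\sigma$, satisfies $\sigma'=\sigma$. Changing the parameters of a polynomial one at a time we get the result.
\end{proof}

We fix $\sigma$ from now on. The following statement is the main step in the proof of Theorem~\ref{the:limit}. Its proof takes up the next two subsections.

\begin{prop}\label{pro:tame-large}
If $\be\in\sigma$ is tame, then $\Cg(\be)$ is large.
\end{prop}

\subsection{Finding a central pair}\label{sec:finding}

Fix a tame pair $\be\in\sigma$, and let $C$ be the $\sigma$-block with $\bv\in C^2$. Since $\be$ and $\bv$ are tame, there is $N$ such that for any nontrivial $\bd\in\Cg(\be)$ and $\bd'\in\Cg(\bv)$ some congruence $\theta\sse\sigma$ of index at most $N$ separates both $\bd$ and $\bd'$. Let $\rho$ be the intersection of all congruences $\theta\sse\sigma$ of index at most $N$. Then $\rho\sse\sigma$ and
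\begin{equation}\label{eq:rho}
\rho\cap\Cg(\be)=\rho\cap\Cg(\bv)=\zz.
\end{equation}
The algebra $\zA=\zS/\rho$ is a subdirect product of algebras with at most $N$ elements. There are finitely many such algebras up to isomorphism, so $\zA$ generates a locally finite variety.

Images in $\zA$ of pairs, sets, relations, and polynomials are marked with a bar. Every polynomial of $\zA$ lifts to a polynomial of $\zS$, and $\ov\sigma$-twins lift to $\sigma$-twins. Let $\tau$ be the image of $\mu|_C$. Let $X$ and $X'$ be the sets of images of the nontrivial pairs from $\Cg(\be)$ and from $\Cg(\bv)$, respectively. By (\ref{eq:rho}) these images are nontrivial. Note also that $X'|_{\ov C}\sse\tau$.

\begin{lemma}\label{lem:quotient}
\mbox{}
\begin{itemize}
\item[(1)] $\zA$ has a snag with $E_0\times E_1\sse\tau$.
\item[(2)] A unary polynomial $f$ of $\zS$ is live on $C$ if and only if $\ov f$ does not collapse $\tau$. Consequently, if a unary polynomial of $\zA$ collapses $\tau$, then so do its $\ov\sigma$-twins.
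\item[(3)] Let $Y\in\{X,X'\}$ and $\bd\in Y$. All nontrivial pairs from $\Tol_\zA(\bd)$ belong to $Y$. If a unary polynomial $g$ of $\zA$ does not collapse $\tau$, then there is a translation $p$ such that $p(\bd)\in\ov C^2$ and $gp(\bd)\in Y$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $t$ be a Taylor term, and let $E$ be the closure under $t$ of the two components of $\bv$. As $t$ is idempotent, $E^2\sse\mu|_C$. The set $\ov E$ is finite and has at least two elements. Apply Corollary~\ref{cor:snag} to the algebra $(\ov E;t)$. This is the only use of the Taylor term.

(2) If $\ov f$ does not collapse $\tau$, then $f$ is clearly live on $C$. Conversely, if $f$ is live on $C$, then by Lemma~\ref{lem:large}(1) there is a translation $p$ with $p(\bv)\in\mu|_C$ and $fp(\bv)$ nontrivial. By (\ref{eq:rho}) the image of $fp(\bv)$ is nontrivial. The second assertion now follows from Proposition~\ref{pro:twins}.

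(3) The first assertion follows by lifting polynomials. For the second one, lift $\bd$ to $\Cg(\be)$ or $\Cg(\bv)$, lift $g$ to a polynomial live on $C$, and use Lemma~\ref{lem:large}(1) and (\ref{eq:rho}).
\end{proof}

\begin{lemma}\label{lem:generic}
There are a finite subalgebra $\zB$ of $\zA$ meeting every $\ov\sigma$-block and a pair $\bd\in X|_B$ such that
\begin{itemize}
\item[(1)] $\zB$ satisfies (H1) and (H2) with respect to the congruence $\ov\sigma|_B$, its block $D=B\cap\ov C$, and the relation $\tau|_D$;
\item[(2)] $\bd$ is $\ov\sigma$-central in $\zA$.
\end{itemize}
\end{lemma}

\begin{proof}
We construct finite subalgebras $\zB_0\sse\dots\sse\zB_N$ of $\zA$ and pairs $\bd_i\in X|_{B_i}$, $\bd'_i\in X'|_{B_i}$ such that $\Tol_{\zB_i}(\bd_i)$ is a minimal tolerance of $\zB_i$.

Let $\zB_0$ meet every $\ov\sigma$-block and contain the components of $\ov\be$ and $\ov\bv$, as well as the sets and parameters of the snag from Lemma~\ref{lem:quotient}(1). Let $\bd'_0=\ov\bv$, and let $\bd_0$ generate a minimal tolerance of $\zB_0$ contained in $\Tol_{\zB_0}(\ov\be)$.

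Suppose that $\zB_i,\bd_i,\bd'_i$ have been chosen. Let $g_1,\dots,g_k$ be all the unary polynomials of $\zA$ over $B_i$ that do not collapse $\tau$. There are finitely many of them, because $\zA$ generates a locally finite variety. Step $i$ of the construction has three parts.
\begin{itemize}
\item[(a)] If $\bd_i$ is $\ov\sigma$-central in $\zA$, set $\bu_0=\bd_i$. Otherwise choose binary $\ov\sigma$-twins $P,P'$ such that $P'[\bd_i]$ is trivial and $\bu_0=P[\bd_i]$ is nontrivial. In both cases set $\bu'_0=\bd'_i$.
\item[(b)] For $j=1,\dots,k$ use Lemma~\ref{lem:quotient}(3) to choose translations $p_j,p'_j$ such that $p_j(\bu_{j-1})$ and $p'_j(\bu'_{j-1})$ are in $\ov C^2$, and
$$
\bu_j=g_jp_j(\bu_{j-1})\in X,\qquad \bu'_j=g_jp'_j(\bu'_{j-1})\in X'.
$$
\item[(c)] Let $\zB_{i+1}$ be generated by $B_i$ and the parameters used in (a) and (b). Set $\bd'_{i+1}=\bu'_k$, and let $\bd_{i+1}$ generate a minimal tolerance of $\zB_{i+1}$ contained in $\Tol_{\zB_{i+1}}(\bu_k)$.
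\end{itemize}

By the choice of $N$ and $\rho$, there is a congruence $\theta\sse\ov\sigma$ of $\zA$ of index at most $N$ that separates $\bd_N$ and $\bd'_N$. Each of the pairs $\bd_i,\bd'_i,\bu_j,\bu'_j$, at every step, generates a congruence containing $\bd_N$ or $\bd'_N$. So $\theta$ separates all these pairs. The number of $\theta$-blocks meeting $B_i$ is between $1$ and $N$ and does not decrease with $i$. Hence there is $i<N$ such that $B_i$ and $B_{i+1}$ meet the same $\theta$-blocks. We show that $\zB=\zB_i$ and $\bd=\bd_i$ are as required. The notation below refers to step $i$. For a polynomial $Q$ over $B_{i+1}$, let $Q^\circ$ be obtained by replacing each parameter with a $\theta$-related element of $B$.

\medskip
\noindent
{\sc Claim.} No $g_j$ collapses $\tau|_D$, and no $g_j$ collapses $\Tol_\zB(\bd)|_D$.

\smallskip
We have $p_j(\bu_{j-1})=Q[\bd]$ for some binary polynomial $Q$ over $B_{i+1}$. The pair $Q^\circ[\bd]$ is congruent to $Q[\bd]$ modulo $\theta$, and so belongs to $\Tol_\zB(\bd)|_D$. Its image under $g_j$ is congruent to $\bu_j$ modulo $\theta$, and is therefore nontrivial. In the same way we find a pair in $\Tol_\zB(\bd'_i)|_D$ whose image under $g_j$ is nontrivial. This pair is in $X'|_D\sse\tau|_D$. The claim is proved.

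\medskip
By the Claim, a unary polynomial over $B$ collapses $\tau|_D$ if and only if it collapses $\tau$. So (H2) follows from Lemma~\ref{lem:quotient}(2), while (H1) holds by the choice of $\zB_0$. This proves (1).

The polynomial $f$ given by Lemma~\ref{lem:malcev} does not collapse $\tau|_D$, so it is the restriction of some $g_j$. By the Claim and Proposition~\ref{pro:central}, $\bd$ is $\ov\sigma|_B$-central in $\zB$. Suppose that it is not $\ov\sigma$-central in $\zA$, and consider $P,P'$ from (a). As $\theta\sse\ov\sigma$, the polynomials $P^\circ$ and $(P')^\circ$ are twins in $\zB$. The pair $P^\circ[\bd]$ is nontrivial, because $\theta$ separates $\bu_0$. The pair $(P')^\circ[\bd]$ belongs to $\theta\cap\Tol_\zB(\bd)$. This is a tolerance of $\zB$ that does not contain $\bd$, so by minimality it is $\zz$. Thus $(P')^\circ[\bd]$ is trivial, contrary to the centrality of $\bd$ in $\zB$.
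\end{proof}

\subsection{From a central pair to a large congruence}

\begin{proof}[Proof of Proposition~\ref{pro:tame-large}]
We keep the notation of Section~\ref{sec:finding}. Take $\zB,D,\bd$ from Lemma~\ref{lem:generic}, and $f,W,m$ from Lemma~\ref{lem:malcev} applied to $\zB$. Let $(a,b)\in\Cg(\be)$ be a pair with image $\bd$, and set
$$
T=\Tol_\zS(a,b),\qquad \beta=\Cg(a,b)\sse\Cg(\be).
$$
It suffices to prove that $\beta$ is large. To this end we enclose $\beta|_C$ in an equivalence relation to which Lemma~\ref{lem:closed} applies.

\medskip
\noindent
{\sc Claim 1.} Let $P,P'$ be $n$-ary $\sigma$-twins of $\zS$, and let $\bx,\by\in S^n$ be componentwise $T$-related. If $P'(\bx)$ and $P'(\by)$ have the same image in $\zA$, then $P(\bx)=P(\by)$.

\smallskip
Write the $j$th pair of components as $Q_j[(a,b)]$, and substitute $Q_1,\dots,Q_n$ into $P$ and into $P'$. This gives binary twins. Since $\bd$ is central in $\zA$, the elements $P(\bx),P(\by)$ are $\rho$-related. They are also $\beta$-related, so they are equal by (\ref{eq:rho}).

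\medskip
Fix $o\in W$ and define a polynomial of $\zB$ by
$$
x+y=m(f(x),o,f(y)).
$$
It maps $D^2$ into $W$, and $x+o=o+x=f(x)$ for $x\in D$. By Lemma~\ref{lem:malcev}(2), for every $w\in W$ the polynomial $w+x$ permutes $W$, since it is a twin of $o+x$. The set
$$
G=\{g\in W\mid (o,g)\in\Tol_\zB(\bd)\}
$$
contains $o$ and is closed under $+$. As $G$ is finite, for every $g\in G$ there is $h\in G$ with $g+h=o$.

Lift $+$ to a polynomial of $\zS$, denoted by the same symbol. It maps $C^2$ into $C$. For every $g\in G$ choose $(c_g,c'_g)\in T$ with image $(o,g)$. Form the sum of all the elements $c_h$, $h\in G$, with some fixed order and bracketing, and let $\wh g$ be the value obtained when the summand $c_g$ is replaced with $c'_g$. Then $\wh g\in C$, the image of $\wh g$ is $g$, and $(\wh g,\wh h)\in T$ for all $g,h\in G$. Set
$$
\ve_g(x)=x+\wh g,\qquad \ve=\ve_o.
$$

\noindent
{\sc Claim 2.} On $C$ we have $\ve_h\ve_g=\ve\,\ve_{g+h}$ for all $g,h\in G$. In particular, $\ve_h\ve=\ve\,\ve_h$ on $C$.

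\smallskip
For $z\in C$ apply Claim~1 to the twins $P(x,y)=(z+x)+y$ and $P'(x,y)=(\wh o+x)+y$, and to the tuples $(\wh g,\wh h)$ and $(\wh{g+h},\wh o)$. Both values of $P'$ have image $g+h$.

\medskip
\noindent
{\sc Claim 3.} For every $(z,z')\in T|_C$ there is $g\in G$ with $\ve(z')=\ve_g(z)$.

\smallskip
Let $(z,z')=Q[(a,b)]$. Since $B$ meets every $\ov\sigma$-block, $Q$ has a $\sigma$-twin $Q'$ whose parameters have their images in $B$. Then $\ov{Q'}[\bd]\in\Tol_\zB(\bd)|_D$. Let $(w,w')\in\Tol_\zB(\bd)|_W$ be the image of this pair under $f$. The inverse of the permutation $w+x$ of $W$ is one of its powers, and so is induced by a polynomial of $\zB$. It maps $(w,w')$ to a pair $(o,g)$. Thus $g\in G$ and $w+g=w'$. Both $Q'(b,a)+\wh o$ and $Q'(a,b)+\wh g$ now have image $w'$. The tuples $(b,a,\wh o)$ and $(a,b,\wh g)$ are componentwise $T$-related, so Claim~1 gives $Q(b,a)+\wh o=Q(a,b)+\wh g$, as required.

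\medskip
Choose $k$ for $\ve$ by Lemma~\ref{lem:fitting}. For $z,z'\in C$ write $z\approx z'$ if $\ve^k(z)=\ve^k(z')$. By Claim~2 every $\ve_h$ preserves $\approx$, and by the choice of $k$ the relation $\ve(z)\approx\ve(z')$ implies $z\approx z'$. Let
$$
R=\{(z,z')\in C^2\mid \ve(z')\approx\ve_g(z)\text{ for some }g\in G\}.
$$

\noindent
{\sc Claim 4.} $R$ is an equivalence relation on $C$.

\smallskip
For reflexivity take $g=o$. Suppose $\ve(z')\approx\ve_g(z)$. For every $h\in G$, Claim~2 gives
$$
\ve\,\ve_h(z')=\ve_h\ve(z')\approx\ve_h\ve_g(z)=\ve\,\ve_{g+h}(z),
$$
and hence $\ve_h(z')\approx\ve_{g+h}(z)$. Taking $h$ with $g+h=o$ we obtain symmetry. If in addition $\ve(z'')\approx\ve_h(z')$ for some $h$, then $\ve(z'')\approx\ve_{g+h}(z)$, which gives transitivity.

\medskip
The congruence $\beta\sse\sigma$ is the transitive closure of $T$. So $\beta|_C\sse R$ by Claims~3 and~4. The relation $R$ is defined by a finite disjunction of polynomial equations, and Lemma~\ref{lem:closed} yields $\mu|_C\sse R$. Thus for every $(z,z')\in\mu|_C$ there is $g\in G$ such that
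$$
\ve^{k+1}(z')=\ve^k(z+\wh g)\equiv\ve^k(z+\wh o)=\ve^{k+1}(z)\pmod\beta.
$$
In other words, $\ve^{k+1}$ maps $\mu|_C$ into $\beta$. The polynomial $\ov\ve$ agrees with $f$ on $D$, and so does $\ov\ve^{\,k+1}$. Since $f$ does not collapse $\tau|_D$, the polynomial $\ve^{k+1}$ is live on $C$. By Lemma~\ref{lem:large}(2), $\beta$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:limit}]
We show that every nontrivial pair from $\sigma$ generates a large congruence. If this fails, there is a nontrivial $\bu\in\mu$ for which the set
$$
Z=\{\be\in\sigma\mid \be\text{ is nontrivial and }\Cg(\be)\cap\Cg(\bu)=\zz\}
$$
is nonempty. Membership in a principal congruence is a countable disjunction of formulas, so $Z$ is a countable intersection of definable sets. Along with any $\be$ it contains all nontrivial pairs from $\Cg(\be)$. By Lemma~\ref{lem:tame} it contains a tame pair, which contradicts Proposition~\ref{pro:tame-large}.

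Now by Lemma~\ref{lem:count} every $\sigma$-block has at most $M$ elements. As $\sigma$ has finite index, $\zS$ is finite, contrary to our assumption.
\end{proof}

\section{Finite bases}\label{sec:bases}

\begin{theorem}\label{the:basis}
Every residually finite variety $\cV$ of finite signature with a Taylor term is finitely based.
\end{theorem}

\begin{proof}
Enumerate the identities of $\cV$, and let $\Sigma_n$ consist of the first $n$ of them. Suppose that for every $n$ the set $\Sigma_n$ has a subdirectly irreducible model $\zS_n$ with more than $n$ elements. A nonprincipal ultraproduct $\zS$ of these algebras is infinite and satisfies all identities of $\cV$. Hence $\zS\in\cV$, so $\zS$ is residually finite and has a Taylor term. This contradicts Lemma~\ref{lem:ultraproduct} and Theorem~\ref{the:limit}.

So there is $n$ such that all subdirectly irreducible models of $\Sigma_n$ have at most $n$ elements. Up to isomorphism there are finitely many of them. For each one that is not in $\cV$, add to $\Sigma_n$ an identity of $\cV$ that fails in it. The resulting finite set holds in $\cV$, and all its subdirectly irreducible models belong to $\cV$. By Birkhoff's subdirect representation theorem it is a basis of $\cV$.
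\end{proof}

\begin{corollary}[Park's conjecture for Taylor varieties]\label{cor:park}
Let $\zA$ be a finite algebra of finite signature. If the variety $\var(\zA)$ generated by $\zA$ omits type \one\ and has a finite residual bound, then $\zA$ is finitely based.
\end{corollary}

Although the proof relies on compactness, its conclusion is effective. For congruence meet-semidistributive varieties the decidability assertion below is due to Willard \cite{Wil00}.

\begin{corollary}\label{cor:algorithm}
There is an algorithm that, given a finite algebra $\zA$ of finite signature with a Taylor term and a positive integer $n$, decides whether all subdirectly irreducible members of $\var(\zA)$ have at most $n$ elements, and if they do, outputs a finite basis of identities of $\zA$.
\end{corollary}

\begin{proof}
Let $\Gamma$ be the recursive set of sentences that consists of the identities of $\zA$, the statement that $\mu$ is a nonzero congruence, and the scheme (L1). We claim that $n$ is a bound as required if and only if $\Gamma$ proves that there are at most $n$ elements.

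Every subdirectly irreducible member of $\var(\zA)$, together with its monolith, is a model of $\Gamma$. This gives one direction. Conversely, suppose that $n$ is a bound, and take a model of $\Gamma$. A nonprincipal ultrapower of it over a countable set is a limit algebra in $\var(\zA)$, and is finite by Theorem~\ref{the:limit}. So the model is finite. All its congruences are then definable, so it is subdirectly irreducible and has at most $n$ elements. The claim follows from the completeness theorem.

If $n$ is not a bound, then $\var(\zA)$ contains a finite subdirectly irreducible algebra with more than $n$ elements. Indeed, a finitely generated variety with an infinite subdirectly irreducible member has arbitrarily large finite ones \cite{Quack}. The algorithm searches in parallel for such an algebra among the quotients of the finitely generated free algebras of $\var(\zA)$, and for a proof from $\Gamma$. Exactly one of the searches succeeds.

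If a proof is found, let $\Sigma$ be the set of identities of $\zA$ used in it. Every subdirectly irreducible model of $\Sigma$ has at most $n$ elements. Add to $\Sigma$ a finite basis for the $n$-variable identities of $\zA$, which can be read off the operation tables of the $n$-generated free algebra. The result is a basis of identities of $\zA$.
\end{proof}

\end{document}
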